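\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frc}{\mathfrak{c}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frS}{\mathfrak{S}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Uniform vanishing of syzygies via interpolation determinants}
\author{Claude}
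\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

We show in this note that Mukai's conjecture on the syzygies of adjoint line bundles holds up to a constant in every dimension, once $K_X$ is replaced by a fixed multiple, and that similar uniform bounds hold for syzygies of all higher weights. More precisely, there are integers $a$ and $b$, depending only on $n$, with the following property. If $A$ is any ample line bundle on any smooth complex projective $n$-fold $X$, and $m\ge b$, then
$$K_{p,q}(X,\,aK_X+mA)=0\quad\text{for all } q\ge 2 \text{ and } p<(m/b)^{q-1}$$
(cf. Theorem \ref{main}). In particular, $aK_X+mA$ satisfies property $N_p$ for $m\ge b(p+1)$.

The statement about $N_p$ comes from a numerical criterion in which the line bundle need not be a multiple of anything. For suitable dimensional constants, an ample line bundle $L$ satisfies $N_p$ as soon as
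$$L-aK_X \text{ is nef}\quad\text{and}\quad L^{\dim Z}\cdot Z\ge b(p+1)$$
for all subvarieties $Z\subseteq X$ of positive dimension (cf. Theorem \ref{Np}). This is a version in all dimensions of Green's theorem for curves \cite{green1}. The first condition is automatic when $-K_X$ is nef, and the second is necessary up to the constant when $X$ has no rational curves (Corollary \ref{index}). The same hypotheses give a division theorem for cohomology classes (Theorem \ref{division}). Ein and Popa \cite{ep} divide classes in $H^i(K_Y+mf^*L+B)$ by sections of $f^*L$ for $m\ge \dim Y+2$. Here division starts at $m=2$, and the first $p$ modules of syzygies are linear.

Mukai's conjecture predicted $N_p$ for $K_X+mA$ when $m\ge n+2+p$. Caucci and Park \cite{cp} have recently disproved it in every dimension $n\ge2$. Bounds of this shape are due to Ein and Lazarsfeld \cite{el1} when $A$ is very ample, and to Bangere and Lacini \cite{bl} when $A$ is free. For an arbitrary $A$ one can apply the latter to a free adjoint bundle, such as $K_X+(n+2)A$ by \cite{openai}, but the coefficient of $K_X$ is then $n+2+p$. Criteria in terms of Seshadri constants or intersection numbers were known for special classes, such as abelian varieties and surfaces with $K_X\equiv 0$ \cite{lpp,kl,akl}. For fixed $X$ and $A$, the vanishing of $K_{p,q}$ for $p\le Cm^{q-1}$ and $m\gg0$ was conjectured in \cite{el2} and proved by Park \cite{park}. There $C$ depends on $X$ and $A$, through the dimensions of auxiliary projective embeddings.

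Following Green \cite{green2}, we work on $X\times X^k$ with the ideal $I$ of the union of the diagonals $\{x_0=x_i\}$. In \cite{lpp} and \cite[\S3]{bl} this ideal is realized as a multiplier ideal, at a cost in positivity proportional to $k$. However, as in \cite{voisin} and \cite{ely}, only the part of $I$ which is alternating in $x_1,\dots,x_k$ matters. The main new point, in \S3, is that a smaller multiplier ideal, built from determinants of Hermite interpolation, has the same alternating part and has a cost \emph{independent of $k$}. In \S5 we pass to higher weights by bounding from below the degrees of subvarieties of a general hypersurface section. The material in \S2 consists of known results and variants of known arguments.

The constants are effective but large. For $N_p$ one can take $a=4(2n+2)^n$. The method does not give $a=1$, nor the coefficient $2$ which suffices for very ampleness \cite{demailly,siu}.

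\section{Preliminaries}

Throughout, $X$ is a smooth complex projective variety of dimension $n\ge1$. For $\QQ$-divisors, $D\le D'$ means that $D'-D$ is \emph{nef}. A line bundle $L$ \emph{separates schemes of length $\ell$} if $H^0(L)\to H^0(L_{|\xi})$ is onto for every finite subscheme $\xi$ of length at most $\ell$. For $A$ ample and $1\le e\le n$ we set
$$\sigma_e(A)=\min\{A^e\cdot Z \mid Z\subseteq X \text{ a subvariety of dimension } e\}.$$
If $A$ is very ample, hyperplane sections show that $\sigma_1(A)\le\dots\le\sigma_n(A)=A^n$. Recall that $K_X+(n+1)A$ is always nef, by the cone theorem.

\medskip
\noindent
{\bf Vanishing.}
We use freely the basic facts on multiplier ideals in \cite[Chapters 9 and 11]{positivity}. Koll\'ar's vanishing theorem is needed in the following form.

\begin{lemma}\label{kollar}
Let $h:T\to X$ be a morphism from a smooth projective variety. Let $\Delta$ be an effective $\QQ$-divisor on $T$, let $\frb\neq0$ be an ideal sheaf, and let $G$ be a line bundle with $G\otimes\frb$ globally generated. Suppose that $E$ is a line bundle with
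$$E\sim_{\QQ}K_T+\Delta+\tau G+S+h^*A,$$
where $\tau\in\QQ_{+}$, and the $\QQ$-divisors $S$ and $A$ are semiample and ample respectively. Then $H^j(X,R^ih_*(E\otimes\JJ(\Delta;\frb^\tau)))=0$ for all $i$ and all $j>0$.
\end{lemma}
\begin{proof}
Take a log resolution $\mu:T'\to T$, with $\frb\cdot\OO_{T'}=\OO_{T'}(-F)$. By local vanishing, $E\otimes\JJ(\Delta;\frb^\tau)=R\mu_*E'$ for $E'=\mu^*E+K_{T'/T}-\lfloor\mu^*\Delta+\tau F\rfloor$. As $\tau(\mu^*G-F)+\mu^*S$ is semiample, we have $E'\sim_\QQ K_{T'}+\Delta'+(h\mu)^*A$ with $(T',\Delta')$ a klt simple normal crossings pair. For such a line bundle the vanishing is \cite[Corollary 10.15]{kollar}, applied to $T'\to h(T)$.
\end{proof}

\noindent
{\bf Koszul cohomology.}
Let $L$ be very ample, $V=H^0(L)$ and $M_L=\ker(V\otimes\OO_X\to L)$. The exact sequences
$$0\to\wedge^{p+1}M_L\to\wedge^{p+1}V\otimes\OO_X\to\wedge^pM_L\otimes L\to0$$
show that, for a coherent sheaf $\FF$, the Koszul complex
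\begin{equation}\label{koszul}
\wedge^{p+1}V\otimes H^0(\FF\otimes L^{q-1})\to\wedge^pV\otimes H^0(\FF\otimes L^q)\to\wedge^{p-1}V\otimes H^0(\FF\otimes L^{q+1})
\end{equation}
is exact whenever $H^1(\wedge^{p+1}M_L\otimes\FF\otimes L^{q-1})=0$. For $\FF=\OO_X$ its cohomology is $K_{p,q}(X,L)$. Property $N_p$ means that $K_{p',q}(X,L)=0$ for $p'\le p$ and $q\ge2$. If the positive powers of $L$ have no higher cohomology, the same sequences give
\begin{equation}\label{shift}
K_{p,q}(X,L)\cong H^{q-1}(X,\wedge^{p+q-1}M_L\otimes L)\quad\text{for } q\ge2.
\end{equation}

\medskip
\noindent
{\bf Conductors.}
The next inequality is the classical bound for the conductor of a reduced curve (cf. \cite[IV.11]{serre}).

\begin{lemma}\label{conductor}
Let $R=\CC[[t]]$, and let $\Lambda\subseteq R^{k+1}$ be an $R$-subalgebra of finite colength $\delta$. Let $\epsilon_0,\dots,\epsilon_k$ be the standard basis, and $c_i$ the least integer with $t^{c_i}\epsilon_i\in\Lambda$. Then $\sum c_i\le2\delta$.
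\end{lemma}
\begin{proof}
Let $\Lambda^*\subseteq\CC((t))^{k+1}$ be the dual lattice for the form $\sum x_iy_i$. Since $\Lambda^{**}=\Lambda$, the least order of the $i$-th coordinate of an element of $\Lambda^*$ is $-c_i$. A general $\CC$-linear combination $y$ of generators of $\Lambda^*$ attains all these minima. As $\Lambda$ is a ring, $y\Lambda\subseteq\Lambda^*$. Comparing the determinants of these two lattices gives $\delta-\sum c_i\ge-\delta$.
\end{proof}

\noindent
{\bf Multiplier ideals with small zero locus.}
The following is the Riemann--Roch argument of Siu \cite{siu} and Demailly \cite{demailly}, written for an arbitrary ideal instead of jets at points.

\begin{lemma}\label{small}
Let $A$ be ample and $F=K_X+(n+2)A$. Let $\fra$ be an ideal sheaf which imposes at most $\kappa$ conditions on $H^0(K_X+F+mA)$ for $1\le m\le n+1$, and assume that $A^n>2^n\kappa$. Then there exist $j\ge1$ and a nonzero ideal $\frc\subseteq\fra^j$ such that:

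\noindent
(1) $\frc(2jF)$ is globally generated.

\noindent
(2) The zero scheme $Z$ of $\JJ(\frc^{1/2j})$ is finite, or else $\sigma_{\dim Z}(A)\le2^n\kappa$.
\end{lemma}
\begin{proof}
Let $\frc_j\subseteq\fra^j$ be the base ideal of the subspace $H^0(\fra^j(2jF))$ of $H^0(2jF)$. These ideals form a graded sequence. Put $\JJ=\JJ(\frc_j^{1/2j})$ for $j$ sufficiently divisible, with $\JJ=0$ if all the $\frc_j$ vanish, and let $Z$ be its zero scheme.

Suppose that $1\le m\le n+1$, and let $D$ be the divisor of a nonzero section of $\fra(K_X+F+mA)$. Since $j(n+2-m)A$ is free for $j\gg0$, we have $\OO_X(-jD)\subseteq\frc_j$. Hence
$$\OO_X(-D)=\JJ(D)\subseteq\JJ(\tfrac12D)\subseteq\JJ.$$
Thus the restriction map from $H^0(K_X+F+mA)$ to $Z$ has rank at most $\kappa$. By Kodaira and Nadel vanishing this map is onto, and $\OO_Z(K_X+F+mA)$ has no higher cohomology. So the polynomial $\chi(\OO_Z(K_X+F+mA))$ takes values in $[0,\kappa]$ for $m=1,\dots,n+1$. If $e=\dim Z\ge1$, its $e$-th difference, which is the $A$-degree of $Z$, is at most $2^n\kappa$. In particular $Z\ne X$, and we can take $\frc=\frc_j$.
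\end{proof}

\begin{proposition}\label{separation}
There is an integer $b_1=b_1(n)\ge1$ with the following property. If $L$ is ample, $L\ge2K_X$, and $\sigma_e(L)\ge b_1\ell$ for $1\le e\le n$, then $L$ separates schemes of length $\ell$.
\end{proposition}
\begin{proof}
Put $w=2n(n+3)$ and $b_1=2^n(2w+n)^n+1$. Let $I$ be an ideal of colength at most $\ell$. At each point of its zero locus, $I$ contains a parameter ideal of colength the multiplicity $e(I)$. Moreover $e(I)$ is at most $n!$ times the local colength of $I$, by Lech's inequality \cite{lech}. Hence $I^{2w}$ has colength at most $\binom{2w+n-1}{n}n!\,\ell\le(2w+n)^n\ell$.

Apply Lemma \ref{small} with $A=L$ and $\fra=I^{2w}$. The scheme $Z$ is then finite. The ideal $\JJ=\JJ(\frc^{n/2wj})$ contains $\JJ(\frc^{1/2j})$, so it too has finite colength. By Skoda's theorem, $\JJ\subseteq\JJ(I^n)\subseteq I$. Finally
$$L-K_X-\frac nwF=\frac{L+(2n+7)(L-2K_X)}{4(n+3)}$$
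is ample, so $H^1(L\otimes\JJ)=0$. Therefore $H^0(L)$ maps onto $H^0(L\otimes\OO_X/\JJ)$, and hence onto $H^0(L\otimes\OO_X/I)$.
\end{proof}

\section{Interpolation determinants and multiplier ideals}

Write $P^{s-1}(L)$ for the bundle of jets of order less than $s$ of a line bundle $L$. Its filtration by the bundles $\Sym^j\Omega_X\otimes L$ shows that it has rank $\rho_s=\binom{n+s-1}{n}$, and that
\begin{equation}\label{det}
\det P^{s-1}(L)\sim_\QQ\rho_s\Big(L+\frac{s-1}{n+1}K_X\Big).
\end{equation}

Fix integers $r>s\ge1$ and $k\ge1$, and assume that $L$ separates schemes of length $\rho_r+k\rho_s$. Put $V=H^0(L)$. On $X^{k+1}$, with projections $p_0,\dots,p_k$, consider the evaluation map
$$V\otimes\OO\longrightarrow\cP:=p_0^*P^{r-1}(L)\oplus\bigoplus_{i=1}^kp_i^*P^{s-1}(L),$$
and let $\frb$ be its ideal of maximal minors. Then $\det\cP\otimes\frb$ is globally generated. The ideal $\frb$ is invariant under the group $\frS_k$ permuting $x_1,\dots,x_k$, and it is trivial where $x_0,\dots,x_k$ are distinct. Denote by $I_i$ the ideal of the diagonal $\{x_0=x_i\}$.

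\begin{proposition}\label{estimate}
(1) We have $\frb\subseteq I_i^{\rho_s(r-s)}$ for $1\le i\le k$.

\noindent
(2) Let $U\subseteq X$ be an affine open set on which $L$ is trivial. Let $\Phi=\det(g_j(x_i))_{0\le i,j\le k}$, with $g_0,\dots,g_k\in\OO(U)$. Then every arc $\gamma:\Spec\CC[[t]]\to U^{k+1}$ satisfies
$$\ord_\gamma\frb\le\rho_s\Big((r-s)\sum_{i=1}^k\ord_\gamma I_i+2s\ord_\gamma\Phi\Big).$$
\end{proposition}
\begin{proof}
For (1), the map $V\otimes\OO_X\to P^{r-1}(L)$ is onto, so its kernel $\mathcal K$ is a vector bundle. The ideal $\frb$ is generated by the maximal minors of $p_0^*\mathcal K\to\bigoplus p_i^*P^{s-1}(L)$. A local section of $\mathcal K$ is a function of $(x_0,y)$ vanishing to order $r$ along the diagonal. Its $y$-derivatives of order less than $s$, evaluated at $y=x_i$, lie in $I_i^{r-s}$. So each maximal minor has $\rho_s$ rows with entries in $I_i^{r-s}$.

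For (2), put $R=\CC[[t]]$ and $S=\OO(U)\otimes_\CC R$. The components $\gamma_i$ of $\gamma$ are $R$-algebra homomorphisms $S\to R$, with kernels $\frp_i$. We may assume that $\ord_\gamma\Phi$ is finite. Then the image $\Lambda$ of $(\gamma_0,\dots,\gamma_k):S\to R^{k+1}$ has colength $\delta\le\ord_\gamma\Phi$. We have
$$Q:=\gamma^*\cP=S/\frp_0^r\oplus\bigoplus_{i=1}^kS/\frp_i^s,$$
and $\ord_\gamma\frb$ is the length of the cokernel of $V\otimes R\to Q$.

Let $\bar S$ be the image of $S$ in $Q$. It is a free $R$-module of rank at most $\rho_r+k\rho_s$. So $\bar S/t\bar S$ is the ring of a subscheme of $U$ of at most that length. By hypothesis $V\to\bar S/t\bar S$ is onto, and by Nakayama's lemma so is $V\otimes R\to\bar S$. Thus $\ord_\gamma\frb$ is the length of $Q/\bar S$.

With $c_i$ as in Lemma \ref{conductor}, choose for $1\le i\le k$ an element $\lambda_i\in S$ mapping to $t^{c_i}\epsilon_i\in\Lambda$. Since $I_i$ is generated by the differences $g(x_i)-g(x_0)$, we can also choose $h_i\in\frp_0$ such that $\gamma_i(h_i)$ has order $e_i:=\ord_\gamma I_i$. The element
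$$u_i=\lambda_i^s\,h_i^{r-s}$$
lies in $\frp_0^r$, and in $\frp_j^s$ for all $j\ne i$. Hence $\bar S$ contains the submodule $u_i\cdot(S/\frp_i^s)$ of the $i$-th summand of $Q$. The $\frp_i$-adic filtration shows that multiplication by $u_i$ on $S/\frp_i^s$ has determinant $\gamma_i(u_i)^{\rho_s}$. So this submodule has colength $\rho_s(sc_i+(r-s)e_i)$. As $\bar S$ also maps onto $S/\frp_0^r$, we get
$$\ord_\gamma\frb\le\rho_s\sum_{i=1}^k\big(sc_i+(r-s)e_i\big).$$
It remains to note that $\sum c_i\le2\delta\le2\ord_\gamma\Phi$, by Lemma \ref{conductor}.
\end{proof}

The coefficients in the Proposition do not involve $k$, so $r$ and $s$ can be chosen once and for all. We set
$$s=(2n+2)^n,\qquad r=(2n+2)s,\qquad a_0=4s,\qquad b_0=2\rho_r.$$

\begin{theorem}\label{vanishing}
Let $k\ge1$, and let $L$ be a line bundle on $X$ which separates schemes of length $b_0k$ and satisfies $L\ge a_0K_X$. Let $f:Y\to X$ be a morphism from a smooth projective variety. Let $B$ be a line bundle on $Y$ with $B\sim_\QQ\Delta$, where $\Delta$ has simple normal crossings and coefficients in $[0,1)$. Then, for every line bundle $N\ge\frac34L$ on $X$,
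$$H^j\big(X,\wedge^kM_L\otimes R^if_*\OO_Y(K_Y+B)\otimes N\big)=0\quad\text{for all } i \text{ and all } j>0.$$
\end{theorem}
\begin{proof}
Note that $L$ is very ample, and that Proposition \ref{estimate} applies. Let $T=Y\times X^k$, with projection $\pi:T\to Y$, and put $h=f\circ\pi$. We pull back $\cP$, $\frb$ and the $I_i$ by $f\times\mathrm{id}:T\to X^{k+1}$, without changing notation. The ideal $\frb$ remains nonzero. The $I_i$ define smooth subvarieties $\Gamma_i$ of codimension $n$ which meet transversally, so $I:=\bigcap I_i=\prod I_i=\bigotimes I_i$. Set
$$\tau=\frac{n}{\rho_s(r-s)},\qquad\JJ=\JJ(\pi^*\Delta;\frb^\tau),\qquad E=\pi^*(K_Y+B)+h^*N+\sum_{i=1}^kp_i^*L.$$
The group $\frS_k$ acts on $E$ by permuting the factors, and it preserves $I$ and $\JJ$.

\smallskip
\noindent
\emph{Step 1. Vanishing for $\JJ$.}
By (\ref{det}) we have $\tau\det\cP\sim_\QQ h^*D_r+\sum_{i\ge1}p_i^*D_s$, where
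$$D_u=\tau\rho_u\Big(L+\frac{u-1}{n+1}K_X\Big)\quad\text{for } u=r,s.$$
Since $\rho_r/\rho_s\le(r/s)^n=s$, we have $\tau\rho_u\le n/(2n+1)<\frac12$. Also $\frac{u-1}{n+1}<2s$ and $K_X\le\frac1{4s}L$, so the divisor in parentheses is $\le\frac32L$. Therefore $\frac34L-D_u$ is ample. In particular $N-D_r$ and $L-K_X-D_s$ are ample, and
$$E\sim_\QQ K_T+\pi^*\Delta+\tau\det\cP+\sum_{i\ge1}p_i^*(L-K_X-D_s)+h^*(N-D_r).$$
Lemma \ref{kollar} gives $H^j(X,R^ih_*(E\otimes\JJ))=0$ for $j>0$.

\smallskip
\noindent
\emph{Step 2. The sheaves $E\otimes\JJ$ and $E\otimes I$ have the same alternating part.}
By Proposition \ref{estimate}(1) we have $\JJ\subseteq\JJ(I_i^n)=I_i$, so $\JJ\subseteq I$. For the converse, take affine open sets $U\subseteq X$ and $U'\subseteq f^{-1}(U)$ which trivialize all our line bundles. Any finite subset of $X$ lies in such a $U$, so the invariant open sets $U'\times U^k$ cover $T$.

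The sections of $I$ on $U'\times U^k$ are spanned over $\OO(U')$ by the products $\prod_i(g_i(x_i)-g_i(x_0))$, where $x_0=f(y)$ and $g_i\in\OO(U)$. Hence the alternating sections are spanned by the functions
$$\Phi=\det\big(g_j(x_i)-g_j(x_0)\big)_{1\le i,j\le k}=\det\big(g_j(x_i)\big)_{0\le i,j\le k},\qquad g_0=1.$$
We claim that $\Phi\in\JJ$. We may assume that $\Phi\neq0$. Take a log resolution of $\pi^*\Delta$, $\frb$, $\Phi$ and the $I_i$ over $U'\times U^k$. Let $v$ be the valuation of a prime divisor on it, and $\alpha(v)>0$ its log discrepancy with respect to $(T,\pi^*\Delta)$. We have to show that
\begin{equation}\label{goal}
\tau\,v(\frb)<\alpha(v)+v(\Phi).
\end{equation}
Apply Proposition \ref{estimate}(2) to the image of an arc meeting the divisor transversally at a general point. This gives
$$\tau\,v(\frb)\le n\sum_iv(I_i)+\frac{2n}{2n+1}\,v(\Phi).$$
Consider the components of $\pi^*\Delta$ and the $\Gamma_i$ which pass through a general point of the center of $v$. Their local equations, $n$ for each $\Gamma_i$, are part of a system of coordinates. The union of the corresponding hyperplanes is log canonical, so $n\sum_iv(I_i)\le\alpha(v)$. This proves (\ref{goal}) when $v(\Phi)>0$. If $v(\Phi)=0$, then all the $v(I_i)$ vanish, because $\Phi\in I$. In that case $v(\frb)=0$, and (\ref{goal}) holds again.

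\smallskip
\noindent
\emph{Step 3. Conclusion.}
The map $h$ factors through the finite quotient $T\to T/\frS_k$. By Step 2, the sign-isotypic summands of $R^ih_*(E\otimes\JJ)$ and $R^ih_*(E\otimes I)$ therefore coincide. Now $L$ is globally generated, and it has no higher cohomology since $L-K_X$ is ample. The K\"unneth formula over $Y$ gives
$$R\pi_*\Big(I\otimes\bigotimes_{i\ge1}p_i^*L\Big)\cong f^*M_L^{\otimes k},$$
with $\frS_k$ permuting the factors. By the projection formula, the common summand is $\wedge^kM_L\otimes R^if_*\OO_Y(K_Y+B)\otimes N$. Step 1 finishes the proof.
\end{proof}

\section{Global division and linear syzygies}

The first consequence is a division theorem. For an arbitrary globally generated line bundle, division is possible for $m\ge\dim Y+2$ by \cite[Corollary 4.3]{ep}. Recall that a nef line bundle is \emph{abundant} if its Iitaka and numerical dimensions agree. The trivial bundle is an example.

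\begin{theorem}\label{division}
Let $L$ be a line bundle on $X$ which separates schemes of length $b_0(p+1)$ and satisfies $L\ge a_0K_X$. Let $f:Y\to X$ be a morphism from a smooth projective variety, and $B$ a nef and abundant line bundle on $Y$. Fix $i\ge0$, and put $E_m=H^i(Y,K_Y+mf^*L+B)$. Then the cup product
$$H^0(X,L)\otimes E_{m-1}\longrightarrow E_m$$
is surjective for all $m\ge2$. Moreover, the first $p$ modules of syzygies of $\bigoplus_{m\ge1}E_m$ over $\Sym H^0(X,L)$ are generated by linear relations.
\end{theorem}
\begin{proof}
By Kawamata's lemma (cf. \cite[Lemma 2.2]{ep}), on some smooth birational model of $Y$ there is an effective divisor $F$ such that $jB-F$ is semiample for all sufficiently large and divisible $j$. Passing to a smooth birational model does not change $E_m$, so we may also assume that $F$ has simple normal crossings. Taking $j$ large, we get $B\sim_\QQ\Delta$ with $\Delta$ as in Theorem \ref{vanishing}.

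Put $\FF=R^if_*\OO_Y(K_Y+B)$. Lemma \ref{kollar} and the Leray spectral sequence give $E_m=H^0(\FF\otimes L^m)$ for $m\ge1$. By Theorem \ref{vanishing} we have $H^1(\wedge^kM_L\otimes\FF\otimes L^{q-1})=0$ for $1\le k\le p+1$ and $q\ge2$. So the complexes (\ref{koszul}) are exact for $q\ge2$ in homological degrees at most $p$, which is the assertion.
\end{proof}

For the section ring of $L$ itself we obtain the numerical criterion.

\begin{theorem}\label{Np}
Let $L$ be an ample line bundle on a smooth projective $n$-fold $X$, such that $L-a_0K_X$ is nef, where $a_0=4(2n+2)^n$. Then $L$ is very ample and satisfies $N_p$ under either of the following conditions:

\noindent
(1) $L$ separates schemes of length $b_0(p+1)$.

\noindent
(2) $L^{\dim Z}\cdot Z\ge b_0b_1(p+1)$ for every subvariety $Z\subseteq X$ of positive dimension.
\end{theorem}
\begin{proof}
Condition (2) implies (1), by Proposition \ref{separation}. Under (1), apply Theorem \ref{vanishing} with $Y=X$, $B=0$ and $N=(q-1)L-K_X$. We get $H^1(\wedge^kM_L\otimes L^{q-1})=0$ for $1\le k\le p+1$ and $q\ge2$.
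\end{proof}

\begin{corollary}\label{mukai}
Let $A$ be ample and $P$ nef on $X$.

\noindent
(1) The bundle $a_0K_X+mA+P$ satisfies $N_p$ for $m\ge b_0b_1(p+1)+a_0(n+1)$.

\noindent
(2) If $K_X\le\nu A$ with $\nu\ge0$, then $K_X+mA+P$ satisfies $N_p$ for
$$m\ge\max\{a_0\nu,\ b_0b_1(p+1)+n+1\}.$$
\end{corollary}
\begin{proof}
In both cases the bundle $L$ in question satisfies $L\ge a_0K_X$. Since $K_X+(n+1)A$ is nef, it also satisfies $L\ge b_0b_1(p+1)A$.
\end{proof}

Thus on any given $(X,A)$, and for all but finitely many $p$, Mukai's original statement holds up to a factor depending only on the dimension.

In the absence of rational curves, Theorem \ref{Np} determines the number of linear steps in the resolution up to a dimensional constant. The next statement applies, for instance, to every very ample line bundle on an abelian variety.

\begin{corollary}\label{index}
Assume that $X$ contains no smooth rational curve. Let $L\ge a_0K_X$ be very ample, and let $\sigma=\sigma_1(L)$ be the least degree of a curve on $X$. Then $N_p$ holds if $p+1\le\sigma/(b_0b_1)$, and fails if $p\ge\sigma$.
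\end{corollary}
\begin{proof}
The first part follows from $\sigma_e(L)\ge\sigma$. For the second we use \cite[Theorem 1.1]{eghp}: if $N_p$ holds, and a linear space $\Pi$ of dimension at most $p$ meets $X$ in a finite scheme, then that scheme has length at most $\dim\Pi+1$.

Suppose that $N_p$ holds with $p\ge\sigma$. Choose an integral curve $C\subseteq X$ whose span has the least possible dimension $m$, so that $m\le\sigma\le p$. By minimality, a hyperplane of this span meets $X$ in a finite scheme. Hence $\deg C\le m$. So $C$ is a rational normal curve, a contradiction.
\end{proof}

\section{Syzygies of higher weight}

Syzygies of weight two are controlled by the degrees of curves. We now show that those of weight $q$ are controlled by the degrees of subvarieties of dimension $q-1$. The induction rests on the following statement. For complete intersections in projective space, sharp bounds of this type are due to Chen, Church and Zhao \cite{ccz}, by degeneration.

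\begin{proposition}\label{hypersurface}
For each $n\ge2$ there are integers $u\ge n+2$ and $C\ge1$ with the following property. Let $H$ be very ample on $X$, with $H\ge K_X$. Then a general $Y\in|K_X+uH|$ satisfies
$$\sigma_e(H_{|Y})\ge\sigma_{e+1}(H)/C\quad\text{for } 1\le e\le n-1.$$
\end{proposition}
\begin{proof}
Let $W\subseteq X$ be a subvariety of dimension $e$ and degree $d$. We will show that if $d<\sigma_{e+1}(H)/C$, then $W$ imposes more conditions on $|K_X+uH|$ than it has parameters.

We start with a crude bound. If $G\le mH$ with $m\ge0$, then $(m+n+2)H-G\ge K_X+(n+1)H$. This bundle is therefore globally generated, by Kodaira vanishing and Castelnuovo--Mumford regularity. Since the degree of a nondegenerate variety exceeds its codimension,
\begin{equation}\label{crude}
h^0(W,G)\le h^0(W,(m+n+2)H)\le\big((m+n+2)^n+n\big)\,d.
\end{equation}
Below, $C_1$ and $C_2$ are positive integers depending only on $n$. We put $\beta=2n+5$ and $F=K_X+(n+2)H$.

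\smallskip
\noindent
\emph{Step 1. Equations for $W$.}
The bundle $T_X(K_X+nH)=\Omega_X^{n-1}(nH)$ is globally generated, being a quotient of the corresponding bundle on projective space. Taking $n$ general sections gives an injection $\Omega_X|_W\hookrightarrow\OO_W(K_X+nH)^{\oplus n}$. By (\ref{crude}) and the filtration of the jet bundle, $h^0(W,P^{2n-1}(G)|_W)\le C_1d$ for every line bundle $G\le\beta H$. So the ideal $\fra$ of functions vanishing to order $2n$ along $W$ imposes at most $C_1d$ conditions on $H^0(K_X+F+mH)$ for $1\le m\le n+1$.

Set $C=2^nC_1$, and assume from now on that $d<\sigma_{e+1}(H)/C$. Then $Cd<\sigma_{e'}(H)$ for all $e'>e$. Lemma \ref{small} gives $\frc\subseteq\fra^j$ such that the zero scheme $Z$ of $\JJ(\frc^{1/2j})$ has dimension at most $e$. As $\frc^{1/2j}$ has order at least $n$ along $W$, the variety $W$ is a component of $Z$.

Let $\theta\le1$ be the log canonical threshold of $\frc^{1/2j}$ at the generic point of $W$, and put $\JJ=\JJ(\frc^{\theta/2j})$. The zero locus of $\JJ$ lies in $Z$. At the generic point of $W$ the ideal $\JJ$ is proper and radical, hence equal to $I_W$. Moreover $(\beta-n)H-K_X-\theta F$ is ample. So $\JJ(\beta H)$ is globally generated, by Nadel vanishing and regularity. It follows that $n-e$ general sections of $\JJ(\beta H)$ define a complete intersection $\Sigma$ of dimension $e$, which coincides with $W$ at the generic point of $W$.

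\smallskip
\noindent
\emph{Step 2. Parameters.}
The equations of $\Sigma$ give a map $N_W=\mathcal{H}om(I_W,\OO_W)\to\OO_W(\beta H)^{\oplus(n-e)}$. It is generically an isomorphism, hence injective, as $N_W$ is torsion-free. By (\ref{crude}), $h^0(N_W)\le C_2d$.

\smallskip
\noindent
\emph{Step 3. Conditions.}
Set $u=n\beta+n+C_2+1$ and $m=u-(n-e)\beta$, so that $m-e>C_2$. By the Koszul complex of $\Sigma$ and Kodaira vanishing, $H^0(X,K_X+uH)$ maps onto $H^0(\Sigma,\omega_\Sigma(mH))$. Let $\widetilde W\to W$ be a resolution. The trace map sends $H^0(\omega_{\widetilde W}(mH))$ to $H^0(\omega_\Sigma(mH))$, and it is an isomorphism of sheaves at the generic point of $W$. Hence $W$ imposes at least $h^0(\omega_{\widetilde W}(mH))$ conditions on $|K_X+uH|$.

Let $\phi:\widetilde W\to\PP^e$ be given by a general linear projection. The sheaf $\phi_*\omega_{\widetilde W}(e+1)$ has rank $d$, and it is $0$-regular by Lemma \ref{kollar}. So it contains $\OO_{\PP^e}^{\oplus d}$, and
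$$h^0(\omega_{\widetilde W}(mH))\ge d\cdot h^0(\OO_{\PP^e}(m-e-1))\ge d(m-e)>C_2d.$$

To conclude, the subvarieties of dimension $e$ and degree less than $\sigma_{e+1}(H)/C$ are parametrized by an open subscheme of finite type of the Hilbert scheme. On each of its components the degree $d$ is constant. The component has dimension at most $C_2d$, while each of its members imposes more than $C_2d$ conditions on $|K_X+uH|$. So a general $Y$ contains none of these subvarieties.
\end{proof}

\begin{theorem}\label{rows}
There is an integer $c=c(n)$ with the following property. Let $H$ be very ample on $X$, with $H\ge K_X$, and let $L\ge cH$ be a line bundle. Then $L$ is very ample, and for every line bundle $N\ge\frac34L$ we have
$$H^i(X,\wedge^kM_L\otimes\OO_X(K_X+N))=0\quad\text{for } 1\le i\le n \text{ and } 0\le k\le\sigma_i(H).$$
In particular, $K_{p,q}(X,L)=0$ whenever $2\le q\le n+1$ and $p+q-1\le\sigma_{q-1}(H)$.
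\end{theorem}
\begin{proof}
We require first that $c\ge\max\{a_0,b_0b_1\}$. Then $L\ge a_0K_X$, and $\sigma_e(L)\ge b_0b_1\sigma_1(H)$ for all $e$. By Proposition \ref{separation}, $L$ separates schemes of length $b_0\sigma_1(H)$. The case $i=1$ thus follows from Theorem \ref{vanishing}, or from Kodaira vanishing when $k=0$.

For $i\ge2$ we use induction on $n$. Take $Y\in|K_X+uH|$ as in Proposition \ref{hypersurface}. It is smooth and irreducible, since $K_X+uH$ is very ample. Put $w=\max\{u+3,C\}$ and $H'=wH_{|Y}$. Then
$$H'\ge K_Y\quad\text{and}\quad\sigma_{i-1}(H')\ge\sigma_i(H).$$
We require that $c(n)\ge w\,c(n-1)$, so that the theorem applies to $Y$, $H'$ and $L_{|Y}$. Since $L-Y-K_X$ is ample, $H^0(L)\to H^0(L_{|Y})$ is onto. Hence $M_L|_Y$ is the direct sum of $M_{L_{|Y}}$ and a trivial bundle. Writing $\EE=\wedge^kM_L$, we get by induction
$$H^{i-1}(Y,\EE\otimes\OO_Y(K_Y+N+jY))=0\quad\text{for all } j\ge0.$$
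By adjunction, the maps
$$H^i(X,\EE(K_X+N+jY))\longrightarrow H^i(X,\EE(K_X+N+(j+1)Y))$$
are therefore injective for all $j\ge0$. These groups vanish for $j\gg0$, hence also for $j=0$.

The last assertion follows from (\ref{shift}), taking $N=L-K_X$.
\end{proof}

We can now prove the result announced in the Introduction, in a slightly stronger form.

\begin{theorem}\label{main}
For each $n$ there are positive integers $a$ and $b$ with the following property. Let $X$ be a smooth complex projective $n$-fold, $A$ an ample line bundle, $P$ a nef line bundle, and $m\ge b$. Then $L=aK_X+mA+P$ is very ample, and for $2\le q\le n+1$ we have
$$K_{p,q}(X,L)=0\quad\text{for all } p<\sigma_{q-1}(A)\cdot(m/b)^{q-1}.$$
For $q\ge n+2$ these groups vanish for all $p$.
\end{theorem}
\begin{proof}
With $c$ as in Theorem \ref{rows}, put $w=\max\{2n+2,\,2b_1\}$, $a=2c$ and $b=4cw$. Let $j=\lfloor m/2c\rfloor$, so that $j\ge m/4c=w\cdot m/b\ge w$. Consider
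$$H=2K_X+2jA.$$
Since $K_X+(n+1)A$ is nef, we have $H\ge jA$ and $H\ge K_X$. Clearly also $H\ge2K_X$ and $L\ge cH$. Thus $\sigma_e(H)\ge j^e\sigma_e(A)\ge2b_1$ for all $e$, and $H$ is very ample by Proposition \ref{separation}. So Theorem \ref{rows} applies.

Let $e=q-1\le n$ and $x=\sigma_e(A)(m/b)^e\ge1$. If $p<x$, then
$$p+e<(n+1)x\le w^ex\le j^e\sigma_e(A)\le\sigma_e(H),$$
and hence $K_{p,q}(X,L)=0$. For $q\ge n+2$ the vanishing is immediate from (\ref{shift}).
\end{proof}

\begin{remark}
Let $D$ be any divisor, and choose $d_0$ such that $d_0A+D-aK_X$ is nef. Theorem \ref{main} applies to $dA+D$, with $m=d-d_0$. For section rings of smooth complex varieties, this gives the asymptotic vanishing theorem of \cite{park} with a constant depending only on $n$, valid for all $d\ge d_0+b$. The exponent $q-1$ is optimal for $2\le q\le n$. Indeed, by \cite[Theorem 4.1]{el2}, for $d\gg0$ one has $K_{p,q}(X,dA+D)\ne0$ for some $p=O(d^{q-1})$.
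\end{remark}

\begin{thebibliography}{EGHP}

\bibitem[AKL]{akl} D. Agostini, A. K\"uronya and V. Lozovanu, \emph{Higher syzygies of surfaces with numerically trivial canonical bundle}, Math. Z. \textbf{293} (2019), 1071--1084.

\bibitem[BL]{bl} P. Bangere and J. Lacini, \emph{Syzygies of adjoint linear series on projective varieties}, Duke Math. J. \textbf{174} (2025), 473--499.

\bibitem[CP]{cp} F. Caucci and J. Park, \emph{Counterexamples to Mukai's conjecture on syzygies of algebraic varieties}, arXiv:2612.39869.

\bibitem[CCZ]{ccz} N. Chen, B. Church and J. Zhao, \emph{Curves on complete intersections and measures of irrationality}, arXiv:2406.12101.

\bibitem[De]{demailly} J.-P. Demailly, \emph{Effective bounds for very ample line bundles}, Invent. Math. \textbf{124} (1996), 243--261.

\bibitem[EL1]{el1} L. Ein and R. Lazarsfeld, \emph{Syzygies and Koszul cohomology of smooth projective varieties of arbitrary dimension}, Invent. Math. \textbf{111} (1993), 51--67.

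\bibitem[EL2]{el2} L. Ein and R. Lazarsfeld, \emph{Asymptotic syzygies of algebraic varieties}, Invent. Math. \textbf{190} (2012), 603--646.

\bibitem[ELY]{ely} L. Ein, R. Lazarsfeld and D. Yang, \emph{A vanishing theorem for weight-one syzygies}, Algebra Number Theory \textbf{10} (2016), 1965--1981.

\bibitem[EP]{ep} L. Ein and M. Popa, \emph{Global division of cohomology classes via injectivity}, Michigan Math. J. \textbf{57} (2008), 249--259.

\bibitem[EGHP]{eghp} D. Eisenbud, M. Green, K. Hulek and S. Popescu, \emph{Restricting linear syzygies: algebra and geometry}, Compos. Math. \textbf{141} (2005), 1460--1478.

\bibitem[G1]{green1} M. Green, \emph{Koszul cohomology and the geometry of projective varieties}, J. Differential Geom. \textbf{19} (1984), 125--171.

\bibitem[G2]{green2} M. Green, \emph{Koszul cohomology and the geometry of projective varieties II}, J. Differential Geom. \textbf{20} (1984), 279--289.

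\bibitem[Ko]{kollar} J. Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton University Press, 1995.

\bibitem[KL]{kl} A. K\"uronya and V. Lozovanu, \emph{A Reider-type theorem for higher syzygies on abelian surfaces}, arXiv:1509.08621.

\bibitem[La]{positivity} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[LPP]{lpp} R. Lazarsfeld, G. Pareschi and M. Popa, \emph{Local positivity, multiplier ideals, and syzygies of abelian varieties}, Algebra Number Theory \textbf{5} (2011), 185--196.

\bibitem[Le]{lech} C. Lech, \emph{Note on multiplicities of ideals}, Ark. Mat. \textbf{4} (1960), 63--86.

\bibitem[OAI]{openai} OpenAI, \emph{Fujita's freeness conjecture}, preprint (2026), \texttt{github.com/openai/math}.

\bibitem[Pa]{park} J. Park, \emph{Asymptotic vanishing of syzygies of algebraic varieties}, Comm. Amer. Math. Soc. \textbf{2} (2022), 133--148.

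\bibitem[Se]{serre} J.-P. Serre, \emph{Algebraic groups and class fields}, Springer, 1988.

\bibitem[Si]{siu} Y.-T. Siu, \emph{Effective very ampleness}, Invent. Math. \textbf{124} (1996), 563--571.

\bibitem[Vo]{voisin} C. Voisin, \emph{Green's generic syzygy conjecture for curves of even genus lying on a K3 surface}, J. Eur. Math. Soc. \textbf{4} (2002), 363--404.

\end{thebibliography}

\end{document}
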